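\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZF}{{\rm ZF}}
\newcommand{\ZFC}{{\rm ZFC}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\id}{{\rm id}}
\newcommand{\rng}{{\rm range}}
\newcommand{\res}{{\restriction}}
\newcommand{\bv}[1]{\lVert #1\rVert}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\numberwithin{equation}{section}

\begin{document}

\title[Uncountable dependent choice and ccc forcing]{On uncountable dependent choice and the regularity properties of definable ccc forcing notions}
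\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that ``$\ZF+\DC_{\omega_1}+$all sets of reals have the Baire property'' is consistent relative to $\ZFC$, which answers a question of Woodin. The same holds for $\DC_\kappa$ with $\kappa$ arbitrarily large. We also show that the corresponding theory is inconsistent for every Suslin ccc forcing notion which adds a dominating real.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a problem of Golshani, Horowitz and Shelah \cite{GHS}, which proposes to tell definable forcing notions apart by their regularity properties.

\begin{problem}\label{problem}
Given a Suslin ccc forcing notion $\Q$, determine the consistency strength of the theory
\[
T(\Q):\quad \ZF+\DC_{\omega_1}+\text{all sets of reals are $I_{\Q,\aleph_0}$-measurable}.
\]
\end{problem}

Here $\Q$ comes with a name $\dot\eta$ for its generic real. A Borel set $B$ is \emph{null} if $\Vdash_\Q\dot\eta\notin B$, and \emph{positive} otherwise. The ideal $I_{\Q,\mu}$ consists of the sets covered by $\mu$ null Borel sets. A set is \emph{$I$-measurable} if it equals a Borel set modulo $I$. For Cohen forcing $\mathbb C$, $I_{\mathbb C,\aleph_0}$-measurability is the Baire property, and for random forcing the corresponding notion is Lebesgue measurability.

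If $\DC_{\omega_1}$ is weakened to $\DC$, these theories hold in Solovay's model \cite{So}. Shelah \cite{Sh176} removed the inaccessible cardinal in the Cohen case. He also showed that an $\omega_1$-sequence of distinct reals yields a set which is not Lebesgue measurable (see also \cite{Ra}), so $T(\Q)$ is inconsistent for random forcing. This led to the following.

\begin{question}[Woodin]\label{woodin}
Is $T(\mathbb C)$ consistent?
\end{question}

A positive answer was claimed by Judah and Shelah \cite{JS93}, but that paper was retracted in 2020 because of an irreparable gap. The question is listed as open in \cite{GHS}, as is the problem of finding any $\Q$ for which $T(\Q)$ is consistent, even relative to large cardinals. Recent work of Shelah \cite{Sh1257} combines $\DC_{\omega_1}$ with measurability for the larger ideal $I_{\Q,\aleph_1}$, for specially designed forcing notions $\Q$.

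Our first main result answers Question \ref{woodin}.

\begin{theorem}\label{t1}
Assume $\ZFC$, and let $\kappa$ be an infinite cardinal with $\kappa^{\aleph_0}=\kappa$ and $2^\kappa=\kappa^+$. There is a ccc forcing extension in which
\begin{enumerate}
\item[(a)] the additivity of the meager ideal is $2^{\aleph_0}=\kappa^+$,
\item[(b)] $L(\mathcal P(\kappa))\models$ ``$\ZF+\DC_\kappa+$all sets of reals have the Baire property''.
\end{enumerate}
In particular, $T(\mathbb C)$ is equiconsistent with $\ZFC$.
\end{theorem}

In $L$ there are arbitrarily large such $\kappa$, while $\DC_\kappa$ for all $\kappa$ is the axiom of choice. So the amount of dependent choice cannot be improved. The theorem also answers the question of Judah considered in \cite{JS93}: no inaccessible is needed for a model of $\ZFC$ in which all projective sets have the Baire property and unions of $\aleph_1$ meager sets are meager.

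The main theorem of \cite{GHS} states that if $\Q$ adds a Hechler real, then $T(\Q)$ implies the existence of an inner model with a measurable cardinal. Our second result weakens the hypothesis and replaces the conclusion by a contradiction. We say that $\Q$ \emph{adds a dominating real} if for some Borel function $d$ it is forced that $d(\dot\eta)$ eventually dominates every ground model element of $\omega^\omega$.

\begin{theorem}[$\ZF+\DC$]\label{t2}
Let $\Q$ be a Suslin ccc forcing notion which adds a dominating real. If there is an $\omega_1$-sequence of distinct reals, then some set of reals is not $I_{\Q,\aleph_0}$-measurable. In particular, $T(\Q)$ is inconsistent.
\end{theorem}

For Hechler forcing $\D$ itself, the ideal has additivity $\aleph_1$ by {\L}ab\k{e}dzki and Repick\'y \cite{LR}. For forcing notions adding a Hechler real this is proved in \cite{GHS}, and the inconsistency of $T(\Q)$ in that case can already be deduced from it using Ulam's theorem. Related lower bounds are due to Brendle and L\"owe \cite{BL} for $\D$ and to Khomskii \cite{Kh} for Laver forcing with an analytic filter. The point of Theorem \ref{t2} is that any dominating real suffices.

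The index $\aleph_0$ in Theorem \ref{t2} cannot be raised.

\begin{theorem}\label{t3}
For $\kappa=\omega_1$, the model of Theorem \ref{t1}(b) also satisfies ``$I_{\D,\aleph_1}$ is a proper ideal and all sets of reals are $I_{\D,\aleph_1}$-measurable''.
\end{theorem}

Theorem \ref{t2} is proved in Section \ref{dominating}, and the remaining sections do not depend on it. For Theorem \ref{t1} we follow the plan of \cite{Sh176}: we add Hechler reals and amalgamate. The difficulty is to keep the ccc when amalgamating over subalgebras which are not countably generated. To do so, we attach infinitely many copies at each step, and carry along the automorphisms which shift these copies. Given a countable elementary submodel, the shifts remove the part of a condition which lies outside the model. What remains is handled by a form of Shelah's sweetness.

We work with complete Boolean algebras, so $a\le b$ means that $a$ is stronger than $b$. An \emph{embedding} is an injective complete homomorphism. If $A$ is a complete subalgebra of $B$ and $b\in B$, then $\pi_A(b)$ is the least element of $A$ above $b$. Boolean values are written $\bv{\varphi}$.

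\section{The ideals derived from a Suslin ccc forcing notion adding a dominating real}\label{dominating}

In this section we prove Theorem \ref{t2}. We work in $\ZF+\DC$ and fix $\Q$ and $d$ as in the theorem, coded together with $\dot\eta$ by a real $r$. As usual, the ccc and names for reals are interpreted in $L[r]$. By \cite{JS88}, being a countable maximal antichain of $\Q$ and being a null Borel set are absolute.

The first lemma is close to Shelah's theorem \cite{Sh480} that such a $\Q$ adds a Cohen real.

\begin{lemma}\label{sparse}
There is a Borel map $x\mapsto y_x$ from the reals to the strictly increasing elements of $\omega^\omega$ such that:
\begin{enumerate}
\item[(a)] for each $f\in\omega^\omega$ and each $x$ outside a null set, $y_x(n+1)>f(y_x(n))$ for all but finitely many $n$,
\item[(b)] for each infinite $S\subseteq\omega$, the set $N_S=\{x:\rng(y_x)\cap S\text{ is finite}\}$ is null.
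\end{enumerate}
\end{lemma}

\begin{proof}
Let $K(x)=\{k_n:n<\omega\}$, where $k_0=0$ and $k_{n+1}=k_n+1+d(x)(k_n)$. Let $J$ be the family of all $A\subseteq\omega$ such that some condition forces $A\cap K(\dot\eta)$ to be finite. It is closed under subsets and finite changes. It is analytic, since $p\Vdash k\notin K(\dot\eta)$ says that $p$ is incompatible with all members of a fixed countable antichain.

\begin{claim}
There is a partition $\langle L_n:n<\omega\rangle$ of $\omega$ into consecutive finite intervals such that no member of $J$ includes infinitely many $L_n$.
\end{claim}

\begin{proof}
The property required of the partition is $\Pi^1_1(r)$, so we may work in $L[r]$. Recall that every comeager subset of $\mathcal P(\omega)$ includes a set of the form
\[
\{A: A\cap L_n=z\cap L_n\text{ for infinitely many }n\}
\]
for some interval partition and some $z\subseteq\omega$ (see \cite[Section 2.2]{BJ}).

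Suppose that $J$ includes such a set. Take an almost disjoint family $\langle S_\alpha:\alpha<\omega_1\rangle$ of infinite sets, and put $A_\alpha=z\cup\bigcup_{n\notin S_\alpha}L_n$. Then $A_\alpha\in J$, as witnessed by some $p_\alpha$. For $\alpha\ne\beta$ the set $A_\alpha\cup A_\beta$ is cofinite, so $p_\alpha$ and $p_\beta$ are incompatible. This contradicts the ccc.

By the zero-one law $J$ is therefore meager, and its complement includes a set of the displayed form. As $J$ is closed under subsets, the corresponding partition is as required.
\end{proof}

Let $y_x$ enumerate $\{n:L_n\cap K(x)\neq\emptyset\}$. Clause (b) follows from the claim. For (a), put $f'(k)=\max L_{f(m)}$ for $k\in L_m$, and suppose that $d(x)$ eventually dominates $f'$. For large $n$, if $k$ is the last element of $K(x)\cap L_{y_x(n)}$, then the next element of $K(x)$ exceeds $f'(k)$. Hence $y_x(n+1)>f(y_x(n))$.
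\end{proof}

The next proof uses an unfolded form of the game from \cite{GRSS}. Almost disjoint families are used in a similar way for Hechler forcing in \cite{BJS,LR}.

\begin{lemma}\label{additivity}
Let $\langle S_\alpha:\alpha<\omega_1\rangle$ be an almost disjoint family of infinite sets. Every positive Borel set $B$ meets $N_{S_\alpha}$ for all but countably many $\alpha$.
\end{lemma}

\begin{proof}
The analytic set $\{y_x:x\in B\}$ is the projection of a $G_\delta$ set $H\subseteq\omega^\omega\times2^\omega$. Given a nonempty increasing finite sequence $s$ and a binary sequence $u$ of the same length, consider the following game. In each round I plays some $m<\omega$. Then II appends to $s$ an integer larger than $m$ and than all earlier entries, and appends a bit to $u$. Player II wins if the resulting pair is in $H$. These games are determined.

Suppose that I has a winning strategy in each of them, and fix such strategies. Let $f(k)$ be the largest move which any of them prescribes at a position whose increasing sequence ends with $k$; there are only finitely many such positions. By Lemma \ref{sparse}(a) there are $(y,w)\in H$ and $n_0$ with $y(n+1)>f(y(n))$ for all $n\ge n_0$. Then II defeats the strategy for $(y\res(n_0+1),w\res(n_0+1))$ by following $(y,w)$, a contradiction.

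So II has a winning strategy in one of the games. At each of the countably many positions consistent with it, the set of integers with which it may answer is infinite, hence is included in at most one $S_\alpha$. For every other $\alpha$, player I can make all the answers fall outside $S_\alpha$. The outcome is $y_x$ for some $x\in B\cap N_{S_\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\langle z_\alpha:\alpha<\omega_1\rangle$ be distinct elements of $2^\omega$, and suppose that all sets are measurable. Let $S_\alpha$ be the set of codes of the initial segments of $z_\alpha$, and let $N=\bigcup_\alpha N_{S_\alpha}$. For $x\in N$ put $g(x)=z_\alpha$, where $\alpha$ is least with $x\in N_{S_\alpha}$.

By Lemma \ref{additivity}, the complement of $N$ includes no positive Borel set, so it belongs to the ideal. The sets $\{x\in N:g(x)(n)=1\}$ are measurable as well. Hence $g$ is Borel on some Borel set $B\subseteq N$ with null complement. The fibers of $g$ are in the ideal, so the analytic set $g[B]$ is uncountable and includes a perfect set.

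Since $g[B]\subseteq\{z_\alpha:\alpha<\omega_1\}$, the reals can be well-ordered, and there is a Bernstein set. Singletons are null, so every positive Borel set includes a perfect set. Thus a Bernstein set is not measurable, a contradiction.
\end{proof}

\begin{corollary}
Let $\Q$ be a Suslin ccc forcing notion, defined without parameters, which adds a dominating real. Then ``$\ZF+\DC+$all sets of reals are $I_{\Q,\aleph_0}$-measurable'' is equiconsistent with an inaccessible cardinal.
\end{corollary}

\begin{proof}
The theory holds in Solovay's model. Conversely, it implies by Theorem \ref{t2} that $\omega_1^{L[a]}<\omega_1$ for all reals $a$, so the regular cardinal $\omega_1$ is inaccessible in $L$.
\end{proof}

\section{Capturing conditions by filters}\label{capturing}

From now on we work in $\ZFC$. In this section we isolate the part of sweetness (\cite[Section 7]{Sh176}, see also \cite{St}) which we need. Filters are allowed to be improper, and $F\vee F'$ is the filter generated by $F\cup F'$.

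\begin{definition}
A countable family $\mathcal F$ of filters on a complete Boolean algebra $B$ \emph{captures} $b\in B$ if:
\begin{enumerate}
\item $b$ belongs to every member of $\mathcal F$,
\item if $\langle c_n:n<\omega\rangle$ is eventually in $F$ for each $F\in\mathcal F$, then $b\le\liminf_nc_n=\bigvee_m\bigwedge_{n\ge m}c_n$.
\end{enumerate}
\end{definition}

We identify a filter on a complete subalgebra $A$ of $B$ with the filter it generates on $B$. This does not affect the capturing of elements of $A$, since $c_n$ may be replaced by the largest element of $A$ below it. Note that the principal filter of $b$ alone captures $b$.

\begin{lemma}\label{closure}
\begin{enumerate}
\item[(a)] If $\mathcal F$ captures $b\ne0$, then some member of $\mathcal F$ is proper.
\item[(b)] If $\mathcal F_k$ captures $b_k$ for $k<\omega$, then $\bigcup_k\mathcal F_k$ captures $\bigvee_kb_k$.
\item[(c)] If $\mathcal F$ captures $a$ and $\mathcal F'$ captures $b$, then $\{F\vee F':F\in\mathcal F,\,F'\in\mathcal F'\}$ captures $a\wedge b$.
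\end{enumerate}
\end{lemma}

\begin{proof}
For (a) consider $c_n=0$, and (b) is immediate. For (c) we may assume that both families are nonempty, and enumerate them as $F_i$ and $F'_j$. Suppose that $\langle c_n\rangle$ is eventually in each $F_i\vee F'_j$. Choose $k(n)\to\infty$ with $c_n\in F_i\vee F'_j$ for all $i,j<k(n)$. For such $i,j$ pick $a^n_{ij}\in F_i$ and $b^n_{ij}\in F'_j$ whose meet is below $c_n$, and put
\[
a_n=\bigvee_{i<k(n)}\bigwedge_{j<k(n)}a^n_{ij},\qquad b_n=\bigvee_{j<k(n)}\bigwedge_{i<k(n)}b^n_{ij}.
\]
Then $a_n\wedge b_n\le c_n$. Also $\langle a_n\rangle$ is eventually in each $F_i$, and $\langle b_n\rangle$ is eventually in each $F'_j$. So $a\wedge b\le\liminf c_n$.
\end{proof}

A Hechler condition is a pair $(m,f)\in\omega\times\omega^\omega$. It says of the generic real $\dot d$ that $\dot d\res m=f\res m$ and that $\dot d\ge f$ everywhere. We write $A*\D$ for the completion of the two-step iteration. For an $A$-name $\dot f$, let $[m,\dot f]\in A*\D$ be the corresponding condition. For $s\in\omega^{<\omega}$ of length at least $m$, let $H(m,s)$ be the filter generated by
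\[
\{[m,\dot f]:\dot f\text{ is an $A$-name and }\Vdash s\subseteq\dot f\}.
\]

\begin{lemma}\label{hechler}
Let $a\in A$, $m<\omega$, and let $\dot f$ be an $A$-name for an element of $\omega^\omega$. For each $s$ of length at least $m$, let $\mathcal F_s$ be a family of filters on $A$ capturing $a_s=a\wedge\bv{s\subseteq\dot f}$. Then the filters $F\vee H(m,s)$, for all such $s$ and $F\in\mathcal F_s$, capture $a\wedge[m,\dot f]$.
\end{lemma}

\begin{proof}
Let $\dot f_s$ be $\dot f$ with its first values replaced by $s$. Then $a_s\wedge[m,\dot f_s]\le a\wedge[m,\dot f]$, which gives the first requirement.

Suppose that $\langle c_n\rangle$ is eventually in each of the filters. Let $u_{s,n}\in A$ be the Boolean value of ``some $(m,g)$ with $s\subseteq g$ is below $c_n$ in the quotient $\D$''. If $c_n\in F\vee H(m,s)$, then $u_{s,n}\in F$. Hence $a_s\le\liminf_nu_{s,n}$.

Let $G\subseteq A$ be generic with $a\in G$, and let $f=\dot f^G$. For each $k\geq m$ we have $u_{f\res k,n}\in G$ for all large $n$. So in $V[G]$ we can choose, for all large $n$, functions $g_n\supseteq f\res m$ with $(m,g_n)$ below $c_n$ and $g_n\to f$ pointwise. Their pointwise supremum $g$ belongs to $\omega^\omega$. A Hechler real $d$ over $V[G]$ which satisfies $(m,f)$ is above $g$ from some $l$ on. For large $n$ we have $g_n\res l=f\res l$, so $d$ satisfies $(m,g_n)$. Thus $a\wedge[m,\dot f]\le\liminf c_n$.
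\end{proof}

\section{Amalgamation of Boolean algebras with automorphisms}\label{systems}

In this section we describe the structure carried along the iteration, and show that it survives amalgamation. In the pairs $(t,D)$ below, one should think of $t$ as the shift of a sequence of copies which generate $D$.

\begin{definition}
A \emph{system} is a complete Boolean algebra $B$ together with:
\begin{enumerate}
\item a group $\Gamma_B$ of automorphisms of $B$,
\item a set $\Sigma_B$ of pairs $(t,D)$, where $t\in\Gamma_B$ and $D$ is a complete subalgebra with $t[D]=D$, which is closed under $(t,D)\mapsto(gtg^{-1},g[D])$ for $g\in\Gamma_B$.
\end{enumerate}
A subgroup of $\Gamma_B$ is \emph{open} if it includes the pointwise stabilizer of a countable subset of $B$. A homomorphism $\phi$ from an open subgroup of $\Gamma_X$ to $\Gamma_B$ is \emph{continuous} if $\{g:\phi(g)b=b\}$ is open for every $b\in B$.
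\end{definition}

Countable intersections of open subgroups are open, and so are their conjugates and their continuous preimages.

\begin{definition}\label{morphism}
An embedding $e:X\to B$ between systems is a \emph{morphism} if the following hold, where $X$ is identified with $e[X]$.
\begin{enumerate}
\item[(M1)] There are an open $\Lambda\le\Gamma_X$ and a continuous homomorphism $e_*:\Lambda\to\Gamma_B$ such that $e_*g$ extends $g$, and $(e_*t,D)\in\Sigma_B$ whenever $(t,D)\in\Sigma_X$ and $t\in\Lambda$.
\item[(M2)] There is an open $\Delta\le\Gamma_B$ such that $g\res X\in\Gamma_X$ for all $g\in\Delta$. Moreover, if $(t,D)\in\Sigma_B$ and $t\in\Delta$, then either $t\res X=\id$ or $(t\res X,D)\in\Sigma_X$.
\end{enumerate}
It is \emph{strict} if we can take $\Lambda=\Gamma_X$ and $\Delta=\Gamma_B$.
\end{definition}

The restriction map in (M2) is automatically continuous. It follows that a composition of (strict) morphisms is a (strict) morphism. Every $g\in\Gamma_B$ is a morphism from $B$ to itself, with $g_*$ the conjugation by $g$.

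Let $B$ be a ccc system and $\R\in\{\mathbb C,\D\}$, with generic real $\dot r$. Each $g\in\Gamma_B$ has a unique extension to $B*\R$ which fixes all the values $\bv{\dot r(n)=k}$. We make $B*\R$ a system using these extensions and the same pairs. Every element of $B*\R$ is generated by these values and countably many elements of $B$, so $B\subseteq B*\R$ is a strict morphism.

\begin{lemma}\label{reals}
Let $\iota:B\to B'$ be a strict inclusion of ccc systems. Every embedding $e:B*\R\to B'$ extending $\iota$ is a morphism.
\end{lemma}

\begin{proof}
Let $\Delta\le\Gamma_{B'}$ be the pointwise stabilizer of the elements $e(\bv{\dot r(n)=k})$. Put $\Lambda=\iota_*^{-1}[\Delta]$ and $e_*=\iota_*\res\Lambda$. These elements and $B$ completely generate the range of $e$, so (M1) and (M2) for $e$ follow from the same clauses for $\iota$.
\end{proof}

We now define the amalgamation. Let $X,B_0,B_1$ be ccc systems and $e_l:X\to B_l$ morphisms, with $e_1$ not onto. Identify $X$ with its two images. Write $\Gamma_l,\Sigma_l$ for the structure on $B_l$, write $\Lambda_l,e_{l*},\Delta_l$ for the witnesses for $e_l$, and let $\pi=\pi_X:B_1\to X$. Put
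\[
\Theta=\{g\in\Delta_0:g\res X\in\Lambda_1\},\qquad\theta(g)=e_{1*}(g\res X)\quad(g\in\Theta).
\]
Then $\Theta$ is open in $\Gamma_0$, the homomorphism $\theta:\Theta\to\Gamma_1$ is continuous, and $\theta(g)\res X=g\res X$. Choose representatives $g_\xi$ of the cosets $\xi\in\Xi=\Gamma_0/\Theta$, with $g_{\xi_0}=\id$ for $\xi_0=\Theta$. For $i=(\xi,n)\in\Xi\times\mathbb Z$ put $g_i=g_\xi$, and let $i_0=(\xi_0,0)$.

\subsection*{The algebra}
Let $C$ be the completion of the following forcing. First force with $B_0$. Then force with the finite support product, over $i\in\Xi\times\mathbb Z$, of the quotients of $B_1$ by the generic filters on $X$ induced by $g_i\res X$.

Thus $B_0$ is a complete subalgebra of $C$, and there are embeddings $j_i:B_1\to C$ with $j_i\res X=g_i\res X$. We call $j_i[B_1]$ the \emph{$i$-th copy}. The \emph{basic} elements $b\wedge\bigwedge_{i\in u}j_i(b_i)$, with $b\in B_0$ and $u$ finite, are dense, and
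\begin{equation}\label{free}
\pi_{B_0}\Big(b\wedge\bigwedge_{i\in u}j_i(b_i)\Big)=b\wedge\bigwedge_{i\in u}g_i(\pi b_i).
\end{equation}
If $b\in B_1\setminus X$, then $\pi b\wedge\pi(\neg b)\ne0$, so by \eqref{free} the element $j_i(b)$ lies in no other copy. Let $D_\xi$ be the complete subalgebra generated by $B_0$ and the copies $(\xi,n)$, $n\in\mathbb Z$.

\subsection*{The group}
The following prescriptions agree on the amalgamated subalgebras and respect \eqref{free}, so they define automorphisms of $C$.
\begin{itemize}
\item For $g\in\Gamma_0$, let $\hat g$ extend $g$ by $\hat gj_{\xi,n}=j_{\zeta,n}\theta(h)$, where $gg_\xi=g_\zeta h$ and $h\in\Theta$. The map $g\mapsto\hat g$ is a homomorphism.
\item For $k\in\Gamma_1$ with $k\res X=\id$, let $\tilde kj_{i_0}=j_{i_0}k$, and let $\tilde k$ be the identity on $B_0$ and on the other copies.
\item For $\xi\in\Xi$, let $s_\xi j_{\xi,n}=j_{\xi,n+1}$ for all $n$, and let $s_\xi$ be the identity on $B_0$ and on the other copies.
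\end{itemize}
Let $\Gamma_C$ be the group they generate. Every $\gamma\in\Gamma_C$ restricts to an element of $\Gamma_0$ and permutes the algebras $D_\xi$. It also permutes the copies, with $\gamma j_i=j_{i'}\gamma_i$ for some $\gamma_i\in\Gamma_1$. We have
\begin{equation}\label{shift}
\bigvee_{n<\omega}s_\xi^np=\pi_{B_0}(p)\qquad(p\in D_\xi).
\end{equation}
It is enough to check this for basic $p$. If $q\le\pi_{B_0}(p)$ is basic and nonzero, then for large $n$ the elements $q$ and $s_\xi^np$ involve disjoint sets of copies, so they are compatible by \eqref{free}.

\subsection*{The pairs}
Let $\Sigma_C$ consist of all $(t,D)$, with $t\in\Gamma_C$ and $D$ a complete subalgebra of $C$ with $t[D]=D$, such that:
\begin{enumerate}
\item[(i)] $t\res B_0=\id$ or $(t\res B_0,D)\in\Sigma_0$,
\item[(ii)] if $t$ maps the $i$-th copy onto itself, then either it is the identity there, or $D=j_i[D']$ with $(j_i^{-1}tj_i,D')\in\Sigma_1$,
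\item[(iii)] for every $\xi$, either $t\res D_\xi=\id$ or $D\subseteq D_\xi$.
\end{enumerate}
This set is closed under conjugation, so $C$ is a system. Clearly $(s_\xi,D_\xi)\in\Sigma_C$.

\begin{remark}\label{convention}
We do not yet know that $C$ is ccc. Let $C^0$ be the subalgebra of finite joins of basic elements; it is invariant under $\Gamma_C$. For the time being, ``open'' and ``continuous'' for $C$ refer only to elements of $C^0$, and morphisms from other systems into $C$ take values in $C^0$. Once $C$ is known to be ccc, each of its elements is a countable join from $C^0$. The two readings of ``open'' and ``continuous'' then agree, and we drop the convention.
\end{remark}

\begin{lemma}\label{amalgam}
The inclusion $B_0\subseteq C$ is a strict morphism, and every $j_i$ is a morphism.
\end{lemma}

\begin{proof}
For the inclusion we use $g\mapsto\hat g$. It is continuous, as $\hat g$ fixes $j_{\xi,n}(b)$ whenever $h=g_\xi^{-1}gg_\xi\in\Theta$ and $\theta(h)b=b$. Clause (M2) is (i).

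For (M1), let $(t,D)\in\Sigma_0$. Then $(\hat t,D)$ satisfies (i) and (iii). Suppose that $\hat t$ preserves the copy $(\xi,n)$. Then $h=g_\xi^{-1}tg_\xi\in\Theta$, and $\hat t$ acts on this copy as $\theta(h)$. Let $D'=g_\xi^{-1}[D]$, so $(h,D')\in\Sigma_0$. By (M2) for $e_0$ there are two possibilities. If $h\res X=\id$, then $\theta(h)=\id$. Otherwise $(h\res X,D')\in\Sigma_X$, so $(\theta(h),D')\in\Sigma_1$ and $j_{\xi,n}[D']=D$. Thus (ii) holds.

Since $j_{\xi,n}=s_\xi^n\hat g_\xi j_{i_0}$, it remains to consider $j=j_{i_0}$. Fix $b\in B_1\setminus X$. The stabilizer of $j(b)$ in $\Gamma_C$ preserves the copy $i_0$, and by (ii) it witnesses (M2).

For (M1), let $\Lambda$ be the open group of all $g\in\Delta_1$ such that $g\res X\in\Lambda_0$ and $\bar g:=e_{0*}(g\res X)\in\Theta$. For $g\in\Lambda$, the element $k=g\,\theta(\bar g)^{-1}$ is the identity on $X$. Put
\[
j_*g=\tilde k\,\hat{\bar g}.
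\]
This automorphism acts as $g$ on the copy $i_0$, and agrees with $\hat{\bar g}$ on $B_0$ and on all other copies. Hence $j_*$ is a continuous homomorphism.

Finally, let $(t,D)\in\Sigma_1$ with $t\in\Lambda$. If $t\res X=\id$, then $j_*t=\tilde t$, and $(\tilde t,j[D])$ satisfies (i)--(iii). Otherwise $(t\res X,D)\in\Sigma_X$. Then $(\bar t,D)\in\Sigma_0$, and so $(\hat{\bar t},D)\in\Sigma_C$. It follows that $(j_*t,D)$ satisfies (i), and (ii) for $i\ne i_0$. It satisfies (ii) for $i_0$ because $(t,D)\in\Sigma_1$, and (iii) because $D\subseteq B_0$.
\end{proof}

\section{The iteration and its chain condition}\label{iteration}

Fix $\kappa$ as in Theorem \ref{t1}. We construct an increasing chain $\langle P_\alpha:\alpha<\kappa^+\rangle$ of ccc systems such that $P_\alpha$ and its group have size at most $\kappa$. The inclusions will be strict morphisms with commuting maps $e_*$, and we identify the members of $\Gamma_{P_\alpha}$ with their extensions.

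A \emph{task} is a triple $(X,e_0,e_1)$, where $X$ is one of $P_\alpha$, $P_\alpha*\mathbb C$, $P_\alpha*\D$, and $e_0,e_1$ are morphisms from $X$ to some $P_\gamma$ with $\gamma\geq\alpha$. As $2^\kappa=\kappa^+$, the usual bookkeeping assigns to each $\delta<\kappa^+$ a task with $\gamma\le\delta$, so that every task is treated unboundedly often.

\begin{itemize}
\item $P_0=\{0,1\}$, with the trivial group and no pairs.
\item $P_{\delta+1}$ is the system $C$ of Section \ref{systems}, for the task of stage $\delta$, with $B_0=P_\delta$ and $B_1=P_\delta*\D$.
\item For limit $\delta$, $P_\delta$ is the completion of $\bigcup_{\alpha<\delta}P_\alpha$. Its group and its set of pairs are the unions of the earlier ones.
\end{itemize}

At a limit stage $P_\delta$ is ccc, by the Solovay--Tennenbaum theorem that direct limits of continuous chains of ccc algebras are ccc \cite{ST}. Each of its elements is thus a countable join of earlier ones. This gives continuity, and the other requirements for $P_\alpha\subseteq P_\delta$ to be strict are inherited from the earlier inclusions. The bounds on the sizes follow from the ccc and $\kappa^{\aleph_0}=\kappa$. So the construction can be carried out once we prove the following lemma, which is the main step of the paper. Its final reflection argument is in the spirit of the Y-c.c. of \cite{CZ}.

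\begin{lemma}\label{ccc}
Suppose that the construction has been carried out up to and including $P_\delta$. Then $C=P_{\delta+1}$ is ccc.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be an antichain of nonzero basic elements. Take a countable $M\prec H(\chi)$, for large $\chi$, containing $\mathcal A$, $\delta$ and the construction up to $\delta+1$. Fix $b\in\mathcal A$; we show that $b\in M$. Let $N\prec H(\chi)$ be countable with $M\cup\{b\}\subseteq N$. Remark \ref{convention} applies to $C$ throughout.

For a system $Y\in M$, let $\Gamma_Y^M$ be the pointwise stabilizer of $M\cap Y$ (of $M\cap C^0$ if $Y=C$). It is included in every open subgroup which belongs to $M$. So if $e:Y\to Z$ is a morphism in $M$, with witnesses chosen in $M$, then:
\begin{enumerate}
\item[$(*)_1$] $\Gamma^M_Y\subseteq\Lambda$ and $e_*[\Gamma_Y^M]\subseteq\Gamma_Z^M$,
\item[$(*)_2$] $\Gamma_Z^M\subseteq\Delta$, and the members of $\Gamma_Z^M$ restrict to members of $\Gamma_Y^M$.
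\end{enumerate}
Call $(t,D)\in\Sigma_Y$ an \emph{$M$-pair} if $t\in\Gamma_Y^M$. Call an $M$-pair $(t,D)$ a \emph{piece} of $Y$ if every $M$-pair $(t',D')$ of $Y$ satisfies $t'\res D=\id$ or $D'\subseteq D$. By $(*)_1$, $(*)_2$ and Definition \ref{morphism},
\begin{enumerate}
\item[$(*)_3$] if $(t,D)$ is a piece of $Y$, then $(e_*t,e[D])$ is a piece of $Z$.
\end{enumerate}

Let $\mathcal D$ be the set of $D\in N$ such that $(t,D)$ is a piece of $C$ for some $t$. For $D\in\mathcal D$, write $D\cap N$ as an increasing union of finite subalgebras, and let $T_D$ be the set of all their atoms. Any two members of $T_D$ are comparable or disjoint, and every element of $D\cap N$ is a finite join of members of $T_D$.

A \emph{Hechler filter} is a filter on $C$ generated by $e[H(m,s)]$, where $e\in M$ is a morphism from some $P_\beta*\D$, $\beta\le\delta$, to $C$. Every Hechler filter belongs to $M$.

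A filter is \emph{normal} if it is generated by finitely many Hechler filters $H_1,\dots,H_k$ and elements $p_D\in T_D$, for $D$ in a finite set $\mathcal E\subseteq\mathcal D$, such that:
\begin{enumerate}
\item[$(*)_4$] for each $D\in\mathcal E$ there is a piece $(t,D)$ for which $\bigvee_{n<\omega}t^np_D$ lies in the filter generated by $H_1,\dots,H_k$ and $\{p_E:E\in\mathcal E,\ E\subsetneq D\}$.
\end{enumerate}
It is \emph{supported} by a complete subalgebra $A$ if it has such a presentation in which each $H_l$ is generated by elements of $A$ and each $D\in\mathcal E$ is included in $A$. We count the improper filter as normal and supported by every $A$.

The join of two normal filters supported by $A$ is again such a filter. Indeed, if both presentations use $D$, then either the two elements of $T_D$ are disjoint and the join is improper, or we keep the smaller one together with its witness for $(*)_4$.

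Let $\mathcal N(A)$ be the set of elements of $A$ captured by a family of normal filters supported by $A$. It contains $0$ and $1$ and increases with $A$. By Lemma \ref{closure} it is closed under finite meets and countable joins.

\begin{claim}\label{captured}
Let $\alpha\in N$, $\alpha\le\delta+1$, and let $\alpha^*$ be the least ordinal in $M$ with $\alpha\le\alpha^*$. Let $e\in M$ be a morphism from $P_{\alpha^*}$ to $C$, and let $x\in P_\alpha\cap N$. If $\alpha=\delta+1$, assume that $e=\id$ and that $x$ is basic. Then $e(x)\in\mathcal N(e[P_\alpha])$.
\end{claim}

\begin{proof}
We use induction on $\alpha$. Note that for $\beta\in N\cap\alpha$ the induction hypothesis applies to $e\res P_{\beta^*}\in M$. The case $\alpha=0$ is trivial. If $\alpha$ is a limit, then by the ccc and elementarity $x$ is a countable join of elements of the sets $P_\beta\cap N$, $\beta\in N\cap\alpha$, and we are done.

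Let $\alpha=\beta+1$, and use the notation of Section \ref{systems} for stage $\beta$. Then $x$ is a countable join of basic elements from $N$. Each of these is a finite meet of an element of $P_\beta\cap N$, to which the induction hypothesis applies, and of elements $j_{\xi,n}(v)$ with $\xi,v\in N$. So we may assume that $x=j_{\xi,n}(v)$.

{\bf Case I. $\beta\in M$ and $\xi\in M$.} Then $e'=ej_{\xi,n}$ is a morphism from $P_\beta*\D$ to $C$ which belongs to $M$. The element $v$ is a countable join of elements $a\wedge[m,\dot f]$ with $a,\dot f\in N$. By the induction hypothesis for $\beta$ and $e'\res P_\beta$, each $e'(a\wedge\bv{s\subseteq\dot f})$ is in $\mathcal N(e'[P_\beta])$. By Lemma \ref{hechler}, $e'(a\wedge[m,\dot f])$ is captured by joins of normal filters supported by $e'[P_\beta]$ with the Hechler filters $e'[H(m,s)]$. These joins are normal and supported by $e[P_\alpha]$.

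{\bf Case II. $\beta\notin M$ or $\xi\notin M$.} We first check that $s_\xi\in\Gamma^M_{P_{\alpha^*}}$. Suppose that $\beta\in M$. Then $\alpha^*=\alpha$, and each element of $M\cap P_\alpha$ (of $M\cap C^0$ if $\beta=\delta$) is a countable join of basic elements from $M$. These involve only cosets from $M$, so $s_\xi$ fixes them. Suppose that $\beta\notin M$. Then $\alpha<\alpha^*\le\delta$ and $M\cap\alpha^*\subseteq\beta$, so $\alpha^*$ has uncountable cofinality. Hence $P_{\alpha^*}=\bigcup_{\gamma<\alpha^*}P_\gamma$ and $M\cap P_{\alpha^*}\subseteq P_\beta$, which $s_\xi$ fixes pointwise.

By strictness, every pair of $P_{\alpha^*}$ either acts trivially on $P_\alpha$ or restricts to a pair of $P_\alpha$. So by clause (iii), $(s_\xi,D_\xi)$ is a piece of $P_{\alpha^*}$. By $(*)_3$, $(t,D)=(e_*s_\xi,e[D_\xi])$ is a piece of $C$, and $D\in\mathcal D$.

Now $e(x)$ is a finite join of elements $p\in T_D$. For such $p$, by \eqref{shift} the element $q=\bigvee_nt^np$ belongs to $e[P_\beta\cap N]$. So it is captured by a family $\mathcal F$ of normal filters supported by $e[P_\beta]$. By Lemma \ref{closure}(c), $p=p\wedge q$ is captured by the filters generated by $F\cup\{p\}$ for $F\in\mathcal F$. Since $q\in F$ and $e[P_\beta]\subsetneq D$, these filters are normal, and they are supported by $e[P_\alpha]$.
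\end{proof}

\begin{claim}\label{peel}
Let $F$ be a normal filter, presented by $H_1,\dots,H_k$ and $\langle p_D:D\in\mathcal E\rangle$. There is a Boolean homomorphism $h:C\to C$ which fixes $M\cap C^0$ pointwise and maps $F$ into $H_1\vee\dots\vee H_k$.
\end{claim}

\begin{proof}
Let $D\in\mathcal E$ be maximal under inclusion. Removing $p_D$ leaves a presentation of a normal filter $F'$. By induction on $|\mathcal E|$, it suffices to map $F$ into $F'$.

Let $t$ witness $(*)_4$ for $D$. Put $q=\bigvee_nt^np_D$, so $q\in F'$, and put $q_n=t^np_D\setminus\bigvee_{l<n}t^lp_D$. The elements $\neg q$ and $q_n$ $(n<\omega)$ lie in $D$ and partition unity. Define a homomorphism by
\[
h(x)=(\neg q\wedge x)\vee\bigvee_{n<\omega}(q_n\wedge t^nx).
\]
It fixes whatever $t$ fixes, in particular $M\cap C^0$. We check that it maps the generators of $F$ into $F'$.

First, $h(p_D)=q\in F'$. Next, let $E\in\mathcal E\setminus\{D\}$. Then $E$ is the algebra of a piece and $D\not\subseteq E$. So $t\res E=\id$, and $h(p_E)=p_E$.

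Finally, let $H_l$ be generated by $e[H(m,s)]$, and identify $P_\beta*\D$ with its image under $e\in M$. By $(*)_2$ and (M2) there are two possibilities. If $t$ is the identity on $P_\beta*\D$, then $h$ fixes the generators of $H_l$. Otherwise $(t,D)$ restricts to a pair of $P_\beta*\D$. In that case $D\subseteq P_\beta$, and $t$ preserves $P_\beta$ and fixes the Hechler real. Then $h([m,\dot f])=[m,\dot f']$, where $\dot f'$ is the $P_\beta$-name which equals $t^n\dot f$ below $q_n$ and $\dot f$ below $\neg q$. If $\dot f$ is forced to extend $s$, so is $\dot f'$. Hence $h[H_l]\subseteq H_l$.
\end{proof}

By Claim \ref{captured} for $\alpha=\delta+1$ and Lemma \ref{closure}(a), $b$ belongs to a proper normal filter $F$. Let $h$ and $H=H_1\vee\dots\vee H_k$ be as in Claim \ref{peel}. Then $H\in M$, and $b$ is compatible with every member of $H$, since $H\subseteq F$. By elementarity, some $b'\in\mathcal A\cap M$ is compatible with every member of $H$. As $h(b)\in H$, we get
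\[
h(b\wedge b')=h(b)\wedge b'\neq0.
\]
So $b$ and $b'$ are compatible, and $b=b'\in M$. Thus $\mathcal A$ is countable.
\end{proof}

\section{The Baire property together with $\DC_\kappa$}\label{model}

In this section we prove Theorems \ref{t1} and \ref{t3}. Let $P=\bigcup_{\alpha<\kappa^+}P_\alpha$. By \cite{ST} it is ccc, and hence it is complete. Every subset of $P$ of size at most $\kappa$ lies in some $P_\alpha$. For a generic $G\subseteq P$, let $G_\alpha=G\cap P_\alpha$ and $W=L(\mathcal P(\kappa))^{V[G]}$.

For an embedding $e:X\to P$, let $\pi_e(p)$ be the least $v\in X$ with $p\le e(v)$. By the bookkeeping, Lemma \ref{amalgam} and \eqref{free}, we have the following.
\begin{enumerate}
\item[$(\dagger)$] For every task $(X,e_0,e_1)$ there are arbitrarily large $\delta$ and morphisms $j:P_\delta\to P_{\delta+1}$ such that $je_1=e_0$, and $p_0\wedge j(p_1)\neq0$ whenever $p_0,p_1\in P_\delta$ and $\pi_{e_0}(p_0)\wedge\pi_{e_1}(p_1)\ne0$.
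\end{enumerate}

\begin{lemma}\label{homogeneous}
Let $X=P_\alpha*\R$ with $\R\in\{\mathbb C,\D\}$. Let $\tau$ be an $X$-name for a subset of $\kappa$, and let $\varphi$ be a formula with ordinal parameters. There is $u\in X$ such that $\bv{W\models\varphi(e\tau)}=e(u)$ for every morphism $e$ from $X$ to any $P_\gamma$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of all morphisms between members of the chain, regarded as partial maps on $P$.

\begin{claim}
For $f\in\mathcal M$ and $\gamma<\kappa^+$, some $f'\in\mathcal M$ extends $f$ and has $P_\gamma$ inside its domain and its range.
\end{claim}

\begin{proof}
Apply $(\dagger)$ to the inclusion and $f$. This gives $j\in\mathcal M$ whose domain includes $P_\gamma$, with $jf=\id$. Apply it again, to the inclusion and $j$, to get $f'\in\mathcal M$ with $f'j=\id$. Then $f'$ is as required.
\end{proof}

Given morphisms $e_0,e_1$ on $X$, let $p_0=\bv{W\models\varphi(e_0\tau)}$ and $p_1=\bv{W\models\neg\varphi(e_1\tau)}$. We show that $\pi_{e_0}(p_0)\wedge\pi_{e_1}(p_1)=0$. If not, $(\dagger)$ gives $j\in\mathcal M$ with $je_1=e_0$ and $p_0\wedge j(p_1)\ne0$.

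Pass to a generic extension in which $\mathcal P(P)^V$ is countable. By the claim, there is an automorphism $\Phi\supseteq j$ of $P$ which is the union of an increasing $\omega$-sequence from $\mathcal M$. The restrictions of $\Phi$ and $\Phi^{-1}$ to each $P_\gamma$ are embeddings which belong to $V$.

Take a $V$-generic $G$ containing $p_0\wedge j(p_1)$, and let $G'=\Phi^{-1}[G]$. Every maximal antichain of $P$ in $V$ lies in some $P_\gamma$, so $G'$ is $V$-generic. Every nice name for a subset of $\kappa$ is a $P_\gamma$-name for some $\gamma$, so $V[G]$ and $V[G']$ have the same subsets of $\kappa$, and thus the same model $W$. But $p_0\in G$, $p_1\in G'$ and $(e_1\tau)^{G'}=(e_0\tau)^G$, a contradiction.

Put $u_e=\pi_e(\bv{W\models\varphi(e\tau)})$ and $v_e=\pi_e(\bv{W\models\neg\varphi(e\tau)})$. We have shown that $u_e\wedge v_{e'}=0$ for all $e,e'$, and clearly $u_e\vee v_e=1$. So $u_e$ has a constant value $u$, and $v_e=\neg u$. This $u$ is as required.
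\end{proof}

\begin{lemma}\label{names}
Let $\R\in\{\mathbb C,\D\}$, and let $x\in V[G]$ be $\R$-generic over $V[G_\alpha]$. In $V$ there is a morphism $e$ from $P_\alpha*\R$ to some $P_\gamma$, which is the identity on $P_\alpha$, such that $(e\dot r)^G=x$.
\end{lemma}

\begin{proof}
Let $p\in G$ force that a name $\dot x$ for $x$ is $\R$-generic over $V[G_\alpha]$. Then $e^0(v)=p\wedge\bv{v\in\dot G_\alpha*\dot x}$ defines a complete homomorphism from $P_\alpha*\R$ to the algebra below $p$. Choose $\beta\ge\alpha$ such that its range lies in $P_\beta$, and a stage $\delta$ at which the task $(P_\beta,\id,\id)$ is treated.

The Hechler real of the copy $(\xi_0,0)$, taken modulo $2$ if $\R=\mathbb C$, gives an embedding $e^1$ of $P_\alpha*\R$ into that copy which is the identity on $P_\alpha$. Let $\dot d'$ be the Hechler real of the copy $(\xi_0,1)$, and choose $k$ with $q=p\wedge\bv{\dot d'(0)=k}\in G$. By \eqref{free}, $\neg q$ is compatible with every nonzero value of $e^1$. Hence
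\[
e(v)=(q\wedge e^0(v))\vee(\neg q\wedge e^1(v))
\]
is an embedding into $P_{\delta+1}$. It is the identity on $P_\alpha$, and $(e\dot r)^G=x$. It is a morphism by Lemma \ref{reals}.
\end{proof}

\begin{lemma}\label{borel}
Let $Z\in W$ be a set of reals and $\R\in\{\mathbb C,\D\}$. There are $\alpha<\kappa^+$ and a Borel set $U$ such that $Z$ and $U$ agree on all reals of $V[G]$ which are $\R$-generic over $V[G_\alpha]$.
\end{lemma}

\begin{proof}
The set $Z$ is definable in $W$ from ordinals and some $a\subseteq\kappa$, and $a\in V[G_\alpha]$ for some $\alpha$. Let $\tau$ be a $P_\alpha*\R$-name for a subset of $\kappa$ coding $a$ and $\dot r$. Let $\varphi(\tau)$ say that $\dot r$ satisfies the definition of $Z$, and let $u$ be given by Lemma \ref{homogeneous}. There is a Borel set $U$ coded in $V[G_\alpha]$ such that an $\R$-generic $x$ over $V[G_\alpha]$ is in $U$ if and only if $u\in G_\alpha*x$. For such $x\in V[G]$, take $e$ as in Lemma \ref{names}. Then $e^{-1}[G]=G_\alpha*x$, so
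\[
x\in Z\iff e(u)\in G\iff u\in G_\alpha*x\iff x\in U.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
The tasks $(P_\alpha,\id,\id)$ add Hechler reals, and hence Cohen reals, over every $V[G_\alpha]$. By a theorem of Truss \cite{Tr}, if there are a Cohen real $c$ over a model $V'$ and a dominating real over $V'[c]$, then the union of the meager Borel sets coded in $V'$ is meager. So in $V[G]$ the Cohen reals over each $V[G_\alpha]$ form a comeager set. Any $\kappa$ Borel codes belong to some $V[G_\alpha]$, and $|P|=\kappa^+$, so (a) follows.

By Lemma \ref{borel}, every set of reals in $W$ agrees with a Borel set on a comeager set. As $W$ contains all the reals, the set has the Baire property in $W$.

The verification of $\DC_\kappa$ is standard. In $W$ there is a definable surjection $\Psi:{\rm Ord}\times\mathcal P(\kappa)\to W$. Let $R\in W$ be a relation under which every sequence in $W$ of length less than $\kappa$, from a given set, has a successor in that set. Working in $V[G]$, we build an $R$-chain of length $\kappa$. At step $\zeta$, take the least ordinal $\gamma$ for which some $\Psi(\gamma,a)$ is a successor of the chain so far, choose such an $a=a_\zeta$, and append $\Psi(\gamma,a_\zeta)$. The sequence $\langle a_\zeta:\zeta<\kappa\rangle$ and its initial segments are coded by subsets of $\kappa$, and they determine the corresponding chains inside $W$. So the recursion never stops, and the chain belongs to $W$.
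\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\kappa=\omega_1$. Each $V[G_\alpha]$ has $\aleph_1$ reals, and an enumeration of them belongs to $W$. So in $W$ the set of reals which are not Hechler generic over $V[G_\alpha]$ belongs to $I_{\D,\aleph_1}$, and measurability follows from Lemma \ref{borel}. Any $\aleph_1$ null Borel sets are coded in some $V[G_\alpha]$, and a Hechler real over that model avoids them all. Hence the ideal is proper.
\end{proof}

Our results settle Problem \ref{problem} for Cohen forcing and for all Suslin ccc forcing notions which add a dominating real, but not for every Suslin ccc forcing notion. We do not know whether Cohen forcing is the only positive case.

\begin{question}
Is $T(\Q)$ consistent for some atomless Suslin ccc forcing notion $\Q$ which is not equivalent to Cohen forcing?
\end{question}

\end{document}
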